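\documentclass[11pt]{article}
\usepackage{fullpage,times,natbib}
\usepackage{amsthm,amsmath,amssymb,float}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\zero}{\mathbf{0}}
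\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\title{A Quantum Algorithm with Near-Optimal Query Complexity\\ for Nonsmooth Stochastic Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the number of quantum stochastic gradient queries needed to minimize a Lipschitz convex function over the unit ball of $\reals^d$ to accuracy $\epsilon$. \citet{SZ} gave algorithms using $\tilde O(d^{3/2}\epsilon^{-1})$ and $\tilde O(d^{5/8}\epsilon^{-3/2})$ queries, proved a lower bound of $\Omega(\sqrt d\,\epsilon^{-1})$ for $d\lesssim\epsilon^{-2}$, and left the gap open. We close it with an algorithm that uses $O(\sqrt d\,\epsilon^{-1}\log^4(1/\epsilon))$ queries. The complexity is therefore $\tilde\Theta(\min\{\sqrt d\,\epsilon^{-1},\epsilon^{-2}\})$ in every dimension, and we show that it stays the same when only stochastic function values are available. Without convexity, our methods find a $(\delta,\epsilon)$-stationary point using $\tilde O(\min\{\sqrt d\,\delta^{-1}\epsilon^{-2},\delta^{-1}\epsilon^{-3}\})$ value queries, improving on the known $\tilde O(d^{3/2}\delta^{-1}\epsilon^{-7/3})$. Following \citet{KS}, we treat the smoothed objective as a Lipschitz function and look for a small average of its gradients. We show that the quantum cost of a sum of gradients depends on its total weight and not on its number of terms, and we design a momentum method that tolerates the noise in such sums.
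\end{abstract}

\section{Introduction}

This paper concerns the problem
\[
\min_{\bx\in\cX}~f(\bx)=\E_{\xi\sim\Xi}[F(\bx;\xi)]~,
\]
where $f:\reals^d\to\reals$ is convex and Lipschitz, but need not be smooth, and $\cX$ is a convex subset of the unit ball. Classically, $\Theta(\epsilon^{-2})$ stochastic gradients are necessary and sufficient for accuracy $\epsilon$, whatever the dimension \citep{NY}. A quantum algorithm can run the sampling procedure in superposition, which speeds up mean estimation quadratically in low dimension \citep{CHJ,KO}. On the other hand, nonsmooth convex optimization admits no quantum speedup once the dimension is large enough \citep{GKNS}. The question is what happens between these extremes.

\citet{SZ} initiated the study of this question. They obtained $\tilde O(d^{3/2}\epsilon^{-1})$ queries with a cutting plane method, and $\tilde O(d^{5/8}\epsilon^{-3/2})$ with an accelerated method applied to a smoothing of $f$. They also proved that $\Omega(\sqrt d\,\epsilon^{-1})$ queries are needed when $d\lesssim\epsilon^{-2}$, by a reduction from mean estimation. These bounds agree in constant dimension, but are polynomially far apart in general. For $\epsilon^{-4/5}\ll d\ll\epsilon^{-2}$ they do not even decide whether a quantum speedup exists. As far as we know, they have not been improved. The recent method of \citet{Luo}, which handles heavy tails, uses $\tilde O(\sqrt d\,\epsilon^{-2})$ queries under a bounded second moment.

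We settle the question by showing that the lower bound is the truth. Our algorithm uses $O(\sqrt d\,\epsilon^{-1}\log^4(1/\epsilon))$ queries, and so the quantum query complexity of stochastic convex optimization is
\[
\tilde\Theta\left(\min\left\{\frac{\sqrt d}{\epsilon},\frac1{\epsilon^2}\right\}\right).
\]
Thus \emph{minimizing a nonsmooth convex function costs a quantum algorithm about as much as estimating one of its gradients}, and there is a speedup all the way to $d\approx\epsilon^{-2}$. The same characterization holds for algorithms that only query the values $F(\bx;\xi)$, provided that the components are Lipschitz.

Our approach also applies to nonconvex objectives, where the goal is a $(\delta,\epsilon)$-stationary point in the sense of \citet{Zhang20}. For this task \citet{KS} use $O(d\delta^{-1}\epsilon^{-3})$ classical value queries. \citet{Liu} use $\tilde O(d^{3/2}\delta^{-1}\epsilon^{-7/3})$ quantum value queries, and they raised the problem of reducing the dependence on $d$. We obtain $\tilde O(\min\{\sqrt d\,\delta^{-1}\epsilon^{-2},\delta^{-1}\epsilon^{-3}\})$, which improves their bound by a factor of at least $\tilde\Omega(d\epsilon^{-1/3})$. Both of our results start from the idea of \citet{KS} that one should smooth the objective without paying for the resulting smoothness constant.

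In the convex case our bounds match jointly in all parameters, up to logarithms. In the nonconvex case we prove a matching lower bound only when the initial suboptimality is of order $\delta\epsilon$. This shows that the factor $\sqrt d$ cannot be improved in general, but we do not prove optimality for larger initial gaps. All our results concern query complexity, and we make no claims about gate complexity.

\section{Preliminaries}

\paragraph{Notation.}
Vectors are written in bold, $\norm{\cdot}$ is the Euclidean or Hilbert space norm, and $[n]=\{1,\dots,n\}$. We write $\B(\bx,r)$ for a closed ball, $\vol(r)$ for its volume, and $\Pi_\cX$ for the projection onto $\cX$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and a tilde also hides logarithmic factors.

\paragraph{Nonsmooth analysis.}
For a Lipschitz function $f$, let $\partial f(\by)$ be the Clarke subdifferential, that is, the convex hull of the limits of gradients at points tending to $\by$. The Goldstein subdifferential $\partial_\delta f(\bx)$ is the convex hull of $\bigcup_{\by\in\B(\bx,\delta)}\partial f(\by)$. It is compact.

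\begin{definition}
We say that $\bx$ is $(\delta,\epsilon)$-stationary for $f$ if $\dist(\zero,\partial_\delta f(\bx))\le\epsilon$.
\end{definition}

\paragraph{Randomized smoothing.}
We use a kernel whose square root is Lipschitz. Let $\varphi(\bz)$ be the positive multiple of $(1-\norm{\bz})_+$ with $\int\varphi^2=1$. From now on $\bz$ denotes a random vector with density $\varphi^2$, and
\[
f_\rho(\bx):=\E_{\bz}[f(\bx+\rho\bz)]~.
\]
The function $(1-\norm{\cdot})^2$ has average $\frac{2}{(d+1)(d+2)}$ over the unit ball, so $\int\norm{\nabla\varphi}^2=\frac{(d+1)(d+2)}2\le4d^2$. If $f$ is $L$-Lipschitz, then:
\begin{itemize}
\item $f_\rho$ is $L$-Lipschitz, $|f_\rho-f|\le\rho L$, and $f_\rho$ is convex whenever $f$ is;
\item $\nabla f_\rho(\bx)=\E_\bz[\nabla f(\bx+\rho\bz)]$;
\item $\nabla f_\rho$ has Lipschitz constant at most $\frac L\rho\int\norm{\nabla(\varphi^2)}\le 4dL/\rho$, by Cauchy--Schwarz.
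\end{itemize}

\paragraph{Setting.}
A quantum algorithm alternates between queries and operations that do not depend on the oracle. A query applies the oracle or its inverse, possibly controlled, at a point $\bx\in\reals^d$ that is a measurable function of other registers. We work in the usual idealized model in which registers can hold real numbers. Our results hold for each of the following two oracles, which are those of \citet{SZ} and \citet{Liu} respectively.

\begin{assumption}\label{ass:oracle}
The function $f:\reals^d\to\reals$ is $L$-Lipschitz, and is accessed in one of two ways.
\begin{itemize}
\item \emph{Gradient oracle.} A unitary $O_\bx$ maps $\ket0$ to a state whose first register, if measured, yields a random vector $\bg(\bx)$. We have $\E\norm{\bg(\bx)}^2\le L^2$ for all $\bx$, and $\E[\bg(\bx)]=\nabla f(\bx)$ for almost all $\bx$.
\item \emph{Value oracle.} We have $f=\E_{\xi\sim\Xi}[F(\,\cdot\,;\xi)]$, where $F(\,\cdot\,;\xi)$ is $L(\xi)$-Lipschitz and $\E[L(\xi)^2]\le L^2$. One unitary prepares a superposition whose measurement yields $\xi\sim\Xi$. Another maps $\ket\xi\ket b$ to $\ket\xi\ket{b+F(\bx;\xi)}$. A call to either counts as a query.
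\end{itemize}
\end{assumption}

We will use the fact that measuring two unit vectors $\psi,\psi'$ in the same way gives distributions at total variation distance at most $\norm{\psi-\psi'}$.

\section{Algorithms and Main Results}

We first explain where earlier methods lose, taking $L=1$ and $\cX=\B(\zero,1)$. They run a classical optimizer and supply each of its gradients by a separate call to quantum mean estimation. If there are $M$ iterations, each gradient may have error about $\epsilon\sqrt M$, which costs $\sqrt{d/M}/\epsilon$ queries. The total is $\sqrt{dM}/\epsilon$. In the smoothing method of \citet{SZ}, the smoothness constant of the surrogate dictates $M=d^{1/4}/\epsilon$, which gives $d^{5/8}\epsilon^{-3/2}$. To reach the lower bound in this way, $M$ would have to be polylogarithmic. This runs into the polynomial lower bounds on the number of rounds in parallel convex optimization \citep{Bubeck}.

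\citet{KS} overcame a related obstacle in classical zero-order optimization. They use smoothing only to estimate gradients, and then look for a small \emph{average} of gradients of $f_\rho$ along a short trajectory. The cost of finding such an average is governed by the Lipschitz constant. Their lemma transfers it back to $f$.

\begin{lemma}[\citealp{KS}, Lemma 4]\label{lem:KS}
For all $\rho>0$ and $\nu\ge0$ we have $\partial_\nu f_\rho(\bx)\subseteq\partial_{\nu+\rho}f(\bx)$.
\end{lemma}

They state this for the uniform kernel, but the kernel plays no role. For $\by\in\B(\bx,\nu)$, the vector $\nabla f_\rho(\by)$ is an average of elements of the compact convex set $\partial_{\nu+\rho}f(\bx)$, and so belongs to it.

Averages of gradients are well suited to a quantum algorithm, because it can add up gradients at many points without estimating any one of them. We formalize this as follows. An \emph{accumulator} is a hidden vector, initially zero. An \emph{addition} increases it by $\eta\nabla f_\rho(\bx)$ for a point $\bx$ chosen by the algorithm. \emph{Reading} it returns its content plus independent $\cN(\zero,I)$ noise, and destroys it. An \emph{accumulator algorithm} is a classical randomized algorithm that accesses $f$ only in this way. It may keep many accumulators at once. Its schedule of additions and reads is fixed in advance, but the points $\bx$ may depend on earlier reads.

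\begin{lemma}\label{lem:sim}
Let $\gamma\in(0,1)$. Under Assumption~\ref{ass:oracle}, the output of an accumulator algorithm with $T$ additions of weight $\eta$ can be sampled, up to total variation distance $\gamma$, with $O(1+T\eta L/\gamma^2)$ quantum queries.
\end{lemma}

Only the total weight $T\eta$ matters. We can therefore take a very large number of very small steps, and the smoothness constant of $f_\rho$ will at most enter a logarithm.

It remains to optimize using accumulators. Running sums of gradients can be assembled from accumulators over dyadic time intervals. This is the tree mechanism of differential privacy \citep{Dwork,Chan}, which \citet{ZTC} and \citet{KLT} applied to Goldstein stationarity. The difficulty is that a noisy sum steers the trajectory for a long time, so later gradients are correlated with its noise. The usual analysis of stochastic gradient methods does not cover such noise. Algorithm~\ref{alg:epoch} handles it by keeping one momentum for each time scale, and shrinking each noisy reading slightly before passing it to the next scale. The shrinkage is chosen so that the noise performs an exact Gibbs resampling step. A change of measure then controls all the correlations together.

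\begin{theorem}\label{thm:convex}
Suppose that Assumption~\ref{ass:oracle} holds and $f$ is convex. Let $\cX\subseteq\B(\zero,R)$ be nonempty, closed and convex, and let $\kappa:=LR/\epsilon\ge2$. There is a quantum algorithm that uses
\[
O\left(\min\left\{\sqrt d\,\kappa\log^4\kappa,~\kappa^2\right\}\right)
\]
queries and, with probability at least $2/3$, outputs $\bx\in\cX$ with $f(\bx)-\min_\cX f\le\epsilon$.
\end{theorem}

The first bound is attained by applying Lemma~\ref{lem:sim} to Algorithm~\ref{alg:main}. In Algorithm~\ref{alg:epoch}, $k(t)$ is the largest $k$ such that $2^{k-1}$ divides $t$, and
\[
I_t:=\{t-2^{k(t)-1}+1,\dots,t\}~.
\]
The vector field $G$ is always $\nabla f_\rho$ plus a known field, whose contribution to a sum is added classically.

\begin{algorithm}[H]
\caption{Convex optimization with accumulators}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} $\bc_0\in\cX$, field $G$, parameters $D,\theta,J$, mixing weight $\alpha$, number of epochs $K$.
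\State $N=2^{J-1}$, and $\lambda_t=\frac{2(N-t)}{N(N-1)}$ for $t\in[N-1]$
\For{$i=1,\dots,K$}
\State $(\bx_0,\dots,\bx_{N-1})=\textsc{Epoch}(\bc_{i-1},G,D,\theta,J)$
\State $\bc_i=\Pi_\cX\left(\frac{1-\alpha}N\sum_{t=0}^{N-1}\bx_t+\alpha\sum_{t=1}^{N-1}\lambda_t\bx_t\right)$
\EndFor
\State \textbf{Output:} $\bc_K$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{$\textsc{Epoch}(\bc,G,D,\theta,J)$}\label{alg:epoch}
\begin{algorithmic}[1]
\State \textbf{Input:} Center $\bc$, field $G$, length scale $D>0$, energy scale $\theta>0$, number of levels $J\ge2$.
\State $N=2^{J-1},\quad a=\frac{D}{N\sqrt d},\quad\eta=\frac{ad}{\theta}$
\State Sample $\bx_0$ uniformly from $\B(\bc,D/N)$, and sample $\bv_J\sim\cN(\zero,JI)$
\State For $j=J-1,\dots,1$, sample $\bv_j\sim\cN\big(\frac j{j+1}\bv_{j+1},\frac j{j+1}I\big)$
\State Create accumulators $A_1,\dots,A_{N-1}$
\For{$t=1,\dots,N-1$}
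\State $\bx_t=\bx_{t-1}+a\bv_1$
\State Add $\eta G(\bx_t)$ to every $A_{t'}$ with $t\in I_{t'}$
\State $\by_t=\textsc{Read}(A_t)$ and $k=k(t)$ \Comment{$\by_t\sim\cN\big(\eta\sum_{s\in I_t}G(\bx_s),I\big)$}
\State Resample $\bv_k\sim\cN\big(\frac k{k+1}(\bv_{k+1}-\by_t),\frac k{(k+1)^2}I\big)$
\State For $j=k-1,\dots,1$, resample $\bv_j\sim\cN\big(\frac j{j+1}\bv_{j+1},\frac j{j+1}I\big)$
\EndFor
\State \textbf{Output:} $(\bx_0,\dots,\bx_{N-1})$.
\end{algorithmic}
\end{algorithm}

Several ingredients come from earlier work. Storing a gradient in a phase is due to \citet{Jordan}. It underlies the mean estimator of \citet{CHJ}, and \citet{Verdon} accumulate such phases during training. Our proof of Lemma~\ref{lem:sim} uses the arctangent phases of \citet{KO}. It also uses the principle that weak queries cost their total strength \citep{Cleve}, in the form of the transducers of \citet{BJY} and \citet{CGWZ}. Algorithm~\ref{alg:epoch} is related to Hamiltonian Monte Carlo with partial refreshment \citep{Horowitz}, to thermostats with auxiliary momenta \citep{Ceriotti}, and to optimization by restarted Hamiltonian flow \citep{FW}. Its analysis uses a discrete version of the work identity of \citet{Jarzynski}.

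\paragraph{Nonconvex objectives.}
Each epoch either makes progress or exhibits a small average of gradients near its center. Together with Lemma~\ref{lem:KS}, this gives the following result.

\begin{theorem}\label{thm:nonconvex}
Suppose that Assumption~\ref{ass:oracle} holds, and that we are given $\bc_0$ with $f(\bc_0)-\inf f\le\Delta$. Let $\delta>0$, $0<\epsilon\le L/2$ and $\Delta\ge\delta\epsilon$. There is a quantum algorithm that uses
\[
O\left(\min\left\{\frac{\sqrt d\,L\Delta}{\delta\epsilon^2}\log^{5/2}\frac L\epsilon,~\frac{L^2\Delta}{\delta\epsilon^3}\right\}\right)
\]
queries and, with probability at least $2/3$, outputs a $(\delta,\epsilon)$-stationary point of $f$.
\end{theorem}

If $\nabla f$ is $H$-Lipschitz, then taking $\delta=\epsilon/H$ gives a point with $\norm{\nabla f(\bx)}\le2\epsilon$ after $\tilde O(\sqrt d\,HL\Delta\epsilon^{-3})$ queries. This is the rate that \citet{SZ} obtain from gradient queries in the smooth bounded-variance setting, with $L$ in place of the noise level.

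\paragraph{Optimality.}
For gradient oracles, the first part of the next theorem is essentially due to \citet{SZ}, who derive it from \citet{CHJ}. We give a short direct proof that also covers value oracles and stationarity.

\begin{theorem}\label{thm:lower}
For either oracle, every quantum algorithm that succeeds with probability at least $2/3$ needs, in the worst case:
\begin{enumerate}
\item $\Omega(\min\{\sqrt d\,\kappa,\kappa^2\})$ queries for the task of Theorem~\ref{thm:convex}, if $\cX=\B(\zero,R)$ and $\kappa\ge40$;
\item $\Omega(\min\{\sqrt d\,L/\epsilon,L^2/\epsilon^2\})$ queries for the task of Theorem~\ref{thm:nonconvex}, if $L\ge40\epsilon$ and $\Delta\ge1200\,\delta\epsilon$.
\end{enumerate}
\end{theorem}

\paragraph{High probability guarantee.}
To reduce the failure probability in Theorem~\ref{thm:convex} to $\gamma$, run the algorithm $O(\log(1/\gamma))$ times and compare the outputs. Let $\rho=\epsilon/L$. For $\bx,\by\in\cX$, the difference $f_\rho(\bx)-f_\rho(\by)$ is the mean of a scalar with second moment at most $4L^2R^2$. Depending on the oracle, this scalar is $F(\bx+\rho\bz;\xi)-F(\by+\rho\bz;\xi)$, or $\inner{\bg(\by+s(\bx-\by)+\rho\bz),\bx-\by}$ with $s$ uniform in $[0,1]$. The estimator of \citet{KO} finds such a mean to within $\epsilon$, with probability $2/3$, from $O(\kappa)$ queries. By taking medians, we select an $O(\epsilon)$-optimal point with probability $1-\gamma$ using $O(\kappa\log^2(1/\gamma))$ further queries. The choice $\gamma=1/\kappa$ gives expected error $O(\epsilon)$.

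\section{Proof of Theorem~\ref{thm:convex}}

We first prove Lemma~\ref{lem:sim}. We then analyze a single epoch, and construct a gradient estimator for the high-dimensional regime. None of these three steps assumes convexity. The theorem is derived at the end of the section.

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
\emph{An ideal circuit.}
Represent each accumulator by a register $L^2(\reals^d)$ in the initial state $\phi(\bu)=(2/\pi)^{d/4}e^{-\norm{\bu}^2}$. Note that $\phi^2$ is the density of $\cN(\zero,I/4)$. An ideal addition at $\bx$ multiplies this register by $e^{i\eta\inner{\nabla f_\rho(\bx),\bu}}$. A read applies the Fourier transform and measures. The Fourier transform of $e^{i\inner{\bw,\bu}}\phi(\bu)$ has squared modulus proportional to $e^{-\norm{\bp-\bw}^2/2}$, so this circuit reproduces the accumulator algorithm exactly.

We defer all measurements to the end. The algorithm's random choices and the outcomes of its reads are then held in registers that are used only as controls. We call their contents the \emph{history}. Each query point is a function of the history so far.

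\emph{Directional samples.}
For the gradient oracle and the value oracle respectively, define
\[
Y_{\bx,\bu}=\inner{\bg(\bx+\rho\bz),\bu}
\qquad\text{and}\qquad
Y_{\bx,\bu}=\frac{F(\bx+\rho\bz+\tau\bu;\xi)-F(\bx+\rho\bz-\tau\bu;\xi)}{2\tau}~,
\]
where $\tau>0$ is chosen below. For every $\bx$, and for $\bu\sim\cN(\zero,I/4)$, we claim that
\begin{equation}\label{eq:Y}
\E[Y_{\bx,\bu}^2]\le L^2,\qquad
\E_\bu\big|\E[Y_{\bx,\bu}\mid\bu]-\inner{\nabla f_\rho(\bx),\bu}\big|\le\frac{d^2L\tau}{2\rho}~.
\end{equation}
For the gradient oracle the first bound is immediate and the bias is zero. For the value oracle, fix $\bz$ and $\xi$. Then $Y_{\bx,\bu}$ is an odd, $L(\xi)$-Lipschitz function of $\bu$, so the Gaussian Poincar\'e inequality bounds its second moment by $L(\xi)^2/4$. (This use of a symmetric difference follows \citealp{Shamir}.) Its conditional mean is $(f_\rho(\bx+\tau\bu)-f_\rho(\bx-\tau\bu))/2\tau$. This is within $2dL\tau\norm{\bu}^2/\rho$ of $\inner{\nabla f_\rho(\bx),\bu}$, and $\E\norm{\bu}^2=d/4$. This proves \eqref{eq:Y}.

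Let $P$ be the unitary that prepares, in a work register, the superposition over $(\bz,\bg(\bx+\rho\bz))$ or over $(\bz,\xi)$. Let $\sY$ be multiplication by $Y_{\bx,\bu}/L$, conjugated by $P$. This is a self-adjoint operator controlled by $(\bx,\bu)$, and measuring it in the work state $\ket0$ yields a sample of $Y_{\bx,\bu}/L$. For $\omega>0$ define the unitary
\[
C_\omega(\sY):=(1+i\omega\sY)(1-i\omega\sY)^{-1}=e^{2i\arctan(\omega\sY)}~.
\]
It can be implemented with $O(1)$ queries: apply $P$, compute $Y_{\bx,\bu}$, apply the phase, uncompute, and apply $P^{-1}$.

\emph{Weak queries.}
Replace each ideal addition by $n$ gates $C_\omega(\sY)$ with $\omega=\eta L/2n$, each acting on a fresh work register. Consider a circuit in which any of the additions have been replaced. Conditional on the history, its state is a product over accumulators, each grouped with the work registers it has used. The factor of an unread accumulator has the form $\int\phi(\bu)\ket\bu\ket{w_\bu}\,d\bu$ for unit vectors $w_\bu$, since all gates applied to it were unitaries controlled by $\bu$. Hence, before each gate, measuring the history and the relevant accumulator would give a pair $(\bx,\bu)$ in which $\bu\sim\cN(\zero,I/4)$ is independent of $\bx$. In particular, \eqref{eq:Y} shows that the state $\psi$ entering any weak gate satisfies
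\begin{equation}\label{eq:domain}
\norm{\sY\psi}\le1~.
\end{equation}

Replacing one addition changes the state by a vector of squared norm $\E|e^{iX}-1|^2\le2\E|X|$, where
\[
X=\sum_{l=1}^n2\arctan\Big(\frac{\eta Y_l}{2n}\Big)-\eta\inner{\nabla f_\rho(\bx),\bu}
\]
and $Y_1,\dots,Y_n$ are conditionally independent copies of $Y_{\bx,\bu}$. By $|2\arctan(y/2)-y|\le y^2/8$ and \eqref{eq:Y},
\[
\E|X|\le\frac{\eta^2L^2}{8n}+\frac{\eta L}{\sqrt n}+\frac{\eta d^2L\tau}{2\rho}~.
\]
Choose $n$ and $1/\tau$ large enough that this is at most $\gamma^2/8T^2$. Replacing all $T$ additions then changes the final state by at most $\gamma/2$.

\emph{Compression.}
The resulting circuit consists of $M=Tn$ weak gates $C_\omega(\sY_1),\dots,C_\omega(\sY_M)$, interleaved with oracle-independent unitaries, and $2M\omega=T\eta L$. By \eqref{eq:domain}, we can apply Lemma~\ref{lem:compress} from the appendix. It prepares the final state up to error $2\sqrt{T\eta L/q}$ using $q$ controlled calls to $\bigoplus_tC_1(\sY_t)$. One such call costs $O(1)$ queries: controlled on $t$, swap the relevant accumulator and work register into a fixed location, apply $C_1(\sY)$ at the point determined by $t$ and the history, and swap back. Taking $q=\lceil16T\eta L/\gamma^2\rceil$ makes the total error at most $\gamma$.
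\end{proof}

We now turn to Algorithm~\ref{alg:epoch}. For each $k\le J-1$, the intervals $I_t$ with $k(t)=k$ are disjoint. An epoch therefore makes at most $JN$ additions, and their total weight is at most
\begin{equation}\label{eq:weight}
JN\eta=\frac{J\sqrt d\,D}{\theta}~.
\end{equation}
In the next proposition, $Z$ measures the kinetic energy of the epoch. If it is large on average, the objective decreases. If it is small, the trajectory is short and its gradients nearly cancel. The weights $\lambda_t$ are those of Algorithm~\ref{alg:main}, and they sum to one.

\begin{proposition}\label{prop:epoch}
Let $h:\reals^d\to\reals$ be $\ell$-Lipschitz and let $\beta\ge0$. Let $G$ be a measurable field with $\norm{G}\le\ell$ such that
\begin{equation}\label{eq:weak}
h(\by)\ge h(\bx)+\inner{G(\bx),\by-\bx}-\tfrac\beta2\norm{\by-\bx}^2\qquad\text{for all }\bx,\by~.
\end{equation}
Suppose that $N\ge\max\{(\ell D/\theta)^2,\,8\beta D^2/\theta\}$. Then there is an integrable random variable $Z\ge1$ such that the output of Algorithm~\ref{alg:epoch} satisfies
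\begin{equation}\label{eq:descent}
\E\Big[\frac1N\sum_{t=0}^{N-1}h(\bx_t)\Big]\le h(\bc)+5J\theta-\frac\theta8\,\E[Z]~,
\end{equation}
and, almost surely,
\begin{equation}\label{eq:cert}
\max_t\norm{\bx_t-\bc}\le2D\sqrt Z,\quad
\Big\|\sum_{t=1}^{N-1}\lambda_tG(\bx_t)\Big\|\le\frac{4\theta\sqrt{JZ}}D,\quad
\sum_{t=1}^{N-1}\lambda_t\inner{G(\bx_t),\bx_t-\bc}\le10\theta\sqrt J\,Z~.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Hidden momenta.}
The vector $\bv_j$ is sampled exactly at the times divisible by $2^{j-1}$. Let $t_j$ be the last such time up to $t$. With $\bv_j$ denoting its value after iteration $t$, set
\[
\mm_j^t:=\bv_j-\eta\sum_{s=t_j+1}^tG(\bx_s),\qquad\mm^t:=(\mm_1^t,\dots,\mm_J^t)~.
\]
In particular $\mm_1^t=\bv_1$. For $\mm\in(\reals^d)^J$, define
\[
Q(\mm):=\frac1d\Big(\norm{\mm_1}^2+\sum_{j=2}^J\norm{\mm_j-\mm_{j-1}}^2\Big)~.
\]
Let $\Gamma$ be the law of the first $J$ positions of a random walk with $\cN(\zero,I)$ increments. Its density is proportional to $e^{-dQ/2}$. Under $\Gamma$, the conditional law of $\mm_j$ given $\mm_{j+1},\dots,\mm_J$ is $\cN(\frac j{j+1}\mm_{j+1},\frac j{j+1}I)$. Thus $\mm^0\sim\Gamma$.

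We claim that, given the past, $(\bx_t,\mm^t)$ is obtained from $(\bx_{t-1},\mm^{t-1})$ in two steps. The first applies the map
\[
\Phi(\bx,\mm):=\big(\bx',\,\mm_1-\eta G(\bx'),\dots,\mm_J-\eta G(\bx')\big),\qquad\text{where }\bx'=\bx+a\mm_1~.
\]
The second resamples $\mm_1,\dots,\mm_k$, for $k=k(t)$, from their conditional law under $\Gamma$ given $\mm_{k+1},\dots,\mm_J$.

For the position and for the levels above $k$, this is the definition. For level $k$, note that $t_{k+1}=t-2^{k-1}$, so $\bv_{k+1}-\by_t\sim\cN(\mm_{k+1}^t,I)$ given the past. The new $\bv_k$ is therefore Gaussian with mean $\frac k{k+1}\mm_{k+1}^t$ and covariance $\frac{k^2+k}{(k+1)^2}I=\frac k{k+1}I$, as required. The lower levels are drawn from the required laws explicitly. This proves the claim.

Each iteration adds a bounded vector, applies a linear map and adds Gaussian noise, so the state has finite moments. Write $Q_t=Q(\mm^t)$ and
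\[
\bar Q:=\frac1N\sum_{t=0}^{N-1}Q_t,\qquad Z:=1+Q_0+\bar Q~.
\]
We have $\norm{\mm_1^t}\le\sqrt{dQ_t}$ and $\norm{\mm_J^t}\le\sqrt{JdQ_t}$. Since $N\ge2$,
\begin{equation}\label{eq:radius}
\norm{\bx_t-\bc}\le\frac DN+a\sum_{s=0}^{N-1}\sqrt{dQ_s}\le D\Big(\frac12+\sqrt{\bar Q}\Big)~.
\end{equation}
This gives the first bound in \eqref{eq:cert}.

\emph{Energy error.}
Define
\[
\cE(\bx,\mm):=\frac d\theta\big(h(\bx)-h(\bc)\big)+\frac d2Q(\mm),\qquad
W_t:=\sum_{s=0}^{t-1}\Big(\cE(\Phi(\bx_s,\mm^s))-\cE(\bx_s,\mm^s)\Big)~.
\]
The map $\Phi$ leaves the differences $\mm_j-\mm_{j-1}$, $j\ge2$, unchanged. Moreover $\eta\mm_1=\frac d\theta(\bx'-\bx)$. Using \eqref{eq:weak} at the point $\bx'$, we get
\begin{align*}
\cE(\Phi(\bx,\mm))-\cE(\bx,\mm)
&=\frac d\theta\Big(h(\bx')-h(\bx)-\inner{G(\bx'),\bx'-\bx}\Big)+\frac{\eta^2}2\norm{G(\bx')}^2\\
&\le\frac{d\beta D^2}{2\theta N^2}Q(\mm)+\frac{d\,\ell^2D^2}{2\theta^2N^2}~.
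\end{align*}
Summing, and using the assumption on $N$, gives
\begin{equation}\label{eq:work}
\frac{W_t}d\le\frac{\bar Q}{16}+\frac12~.
\end{equation}

\emph{Change of measure.}
Let $\pi$ be the $\sigma$-finite measure $e^{-d(h(\bx)-h(\bc))/\theta}\,d\bx\,\Gamma(d\mm)$, whose Lebesgue density is proportional to $e^{-\cE}$. Let $C=(eN)^d/\vol(D)$. We show by induction on $t$ that every measurable $\zeta\ge0$ satisfies
\begin{equation}\label{eq:dom}
\E\big[e^{-W_t}\zeta(\bx_t,\mm^t)\big]\le C\int\zeta\,d\pi~.
\end{equation}
On $\B(\bc,D/N)$ we have $h-h(\bc)\le\ell D/N\le\theta$, and $\bx_0$ has density $N^d/\vol(D)$. This gives the case $t=0$.

For the induction step, let $S\zeta$ be the average of $\zeta$ over the resampling at time $t$. Resampling from a conditional law preserves $\Gamma$, so $\int S\zeta\,d\pi=\int\zeta\,d\pi$. The map $\Phi$ is a composition of two shears, so it preserves Lebesgue measure by Fubini's theorem. Applying the induction hypothesis to the function $e^{\cE-\cE\circ\Phi}\cdot(S\zeta)\circ\Phi$ gives
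\[
\E\big[e^{-W_t}\zeta(\bx_t,\mm^t)\big]\le C\int e^{\cE-\cE\circ\Phi}\,(S\zeta)\circ\Phi~d\pi=C\int S\zeta\,d\pi=C\int\zeta\,d\pi~,
\]
which proves \eqref{eq:dom}.

We apply \eqref{eq:dom} to
\[
\zeta(\bx,\mm)=\exp\Big(d\Big[\frac{h(\bx)-h(\bc)}\theta+\frac{Q(\mm)}4-\frac{\norm{\bx-\bc}}D\Big]\Big)~.
\]
Under $\Gamma$, the variable $dQ$ is chi-squared with $Jd$ degrees of freedom, so $\int e^{dQ/4}d\Gamma=2^{Jd/2}$. Also $\int e^{-d\norm{\bx}/D}d\bx=\vol(D)\,d!/d^d\le\vol(D)$. Hence $C\int\zeta\,d\pi\le(eN2^{J/2})^d$. Jensen's inequality, together with \eqref{eq:radius} and \eqref{eq:work}, now gives
\[
\E\Big[\frac{h(\bx_t)-h(\bc)}\theta+\frac{Q_t}4\Big]
\le\E\Big[\frac{\bar Q}{16}+\sqrt{\bar Q}\Big]+2+\Big(\frac{3J}2-1\Big)\ln2
\le\frac{\E[\bar Q]}8+4J~.
\]
The last step uses $\sqrt{\bar Q}\le\bar Q/16+4$ and $J\ge2$. Averaging over $t$ and substituting $\E[\bar Q]=\E[Z]-1-J$ yields \eqref{eq:descent}.

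\emph{Averaged gradients.}
The top level is never resampled. By this fact and summation by parts, for every $t\in[N-1]$,
\begin{align*}
\eta\sum_{s=1}^tG(\bx_s)&=\mm_J^0-\mm_J^t~,\\
\eta\sum_{s=1}^t\inner{G(\bx_s),\bx_s-\bc}&=\inner{\mm_J^0,\bx_0-\bc}-\inner{\mm_J^t,\bx_t-\bc}+a\sum_{s=0}^{t-1}\inner{\mm_J^s,\mm_1^s}~.
\end{align*}
Average both identities over $t\in[N-1]$ and multiply by $\frac2{N\eta}=\frac{2\theta}{D\sqrt d}$. The left-hand sides become the two $\lambda$-weighted sums in \eqref{eq:cert}. For the right-hand sides, we have
\[
\frac1{N-1}\sum_{t=1}^{N-1}\big(\norm{\mm_J^0}+\norm{\mm_J^t}\big)\le\sqrt{Jd}\Big(\sqrt{Q_0}+\sqrt{2\bar Q}\Big)\le2\sqrt{JdZ}
\]
and
\[
a\sum_{s=0}^{t-1}\inner{\mm_J^s,\mm_1^s}\le aNd\sqrt J\,\bar Q\le D\sqrt{Jd}\,Z~.
\]
The first of these gives the second bound in \eqref{eq:cert}. Together with $\norm{\bx_t-\bc}\le2D\sqrt Z$, they bound the last sum in \eqref{eq:cert} by $\frac{2\theta}{D\sqrt d}\cdot5D\sqrt{Jd}\,Z=10\theta\sqrt J\,Z$.
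\end{proof}

In high dimension we use classical first-order methods. The next lemma shows that quantum value queries can supply their gradients with no loss in $d$. For convex functions, approximate subgradients from few value queries were obtained by \citet{vAGGdW} and \citet{CCLW}, and \citet{Kim} use quantum gradient estimation in first-order methods. The estimator below is exactly unbiased and needs no convexity.

\begin{lemma}\label{lem:est}
Under Assumption~\ref{ass:oracle}, for every $\bx$ and $\rho>0$, a constant number of queries produces a classical random vector $\hat\bg$ with $\E[\hat\bg]=\nabla f_\rho(\bx)$ and $\E\norm{\hat\bg}^2\le2L^2$.
\end{lemma}

\begin{proof}
With a gradient oracle, measure $\bg(\bx+\rho\bz)$. With a value oracle, sample $\xi$, let $\Lambda=2d/(\rho L)$, and prepare the state $\psi(\bz)=\varphi(\bz)e^{i\Lambda F(\bx+\rho\bz;\xi)}$. Measure its Fourier transform, obtaining $\bp$. The function $\psi$ is Lipschitz and compactly supported, and $\int\varphi\nabla\varphi=\zero$. Plancherel's theorem therefore gives
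\begin{align*}
\E[\bp\mid\xi]&=\int\bar\psi\,(-i\nabla\psi)=\Lambda\rho\,\E_\bz[\nabla F(\bx+\rho\bz;\xi)]~,\\
\E[\norm{\bp}^2\mid\xi]&=\int\norm{\nabla\psi}^2=\int\norm{\nabla\varphi}^2+\Lambda^2\rho^2\,\E_\bz\norm{\nabla F(\bx+\rho\bz;\xi)}^2\le4d^2+\Lambda^2\rho^2L(\xi)^2~.
\end{align*}
Set $\hat\bg=\bp/(\Lambda\rho)$ and average over $\xi$.
\end{proof}

We can now prove Theorem~\ref{thm:convex}. Let $\rho=\epsilon/4L$. Since $|f-f_\rho|\le\epsilon/4$, it suffices to minimize $f_\rho$ over $\cX$ to accuracy $\epsilon/2$. Projected stochastic gradient descent with the estimator of Lemma~\ref{lem:est} has expected error $O(LR/\sqrt T)$ after $T$ steps. With Markov's inequality, this gives the bound $O(\kappa^2)$.

For the other bound, let
\[
h(\bx)=f_\rho(\bx)+L\,\dist(\bx,\cX),\qquad G(\bx)=\nabla f_\rho(\bx)+L\frac{\bx-\Pi_\cX\bx}{\norm{\bx-\Pi_\cX\bx}}~,
\]
where the last term is zero on $\cX$. Then $h$ is convex and $G$ is a subgradient of it, so we may take $\ell=2L$ and $\beta=0$ in Proposition~\ref{prop:epoch}. Also $h(\Pi_\cX\bx)\le h(\bx)$, so $h$ attains its minimum $h^*=\min_\cX f_\rho$ at some $\bx^*\in\cX$. Run Algorithm~\ref{alg:main} with
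\[
D=2R,\qquad\alpha=\frac1{224\sqrt J},\qquad\theta=\frac{\alpha\epsilon}{100J},\qquad K=\Big\lceil\frac{\ln(40\kappa)}\alpha\Big\rceil~.
\]
Here $J\ge2$ is the least integer with $2^{J-1}\ge(\ell D/\theta)^2$. The right-hand side is $O(J^3\kappa^2)$, so $J=O(\log\kappa)$.

Consider an epoch with center $\bc\in\cX$, so that $\norm{\bc-\bx^*}\le D$. By convexity, \eqref{eq:cert} and $Z\ge1$,
\[
\sum_t\lambda_t\big(h(\bx_t)-h^*\big)\le\sum_t\lambda_t\inner{G(\bx_t),\bx_t-\bc}+\Big\langle\sum_t\lambda_tG(\bx_t),\bc-\bx^*\Big\rangle\le14\theta\sqrt J\,Z~.
\]
Combining this with \eqref{eq:descent} and the definition of $\bc_i$, we obtain
\begin{align*}
\E[h(\bc_i)-h^*\mid\bc_{i-1}]
&\le(1-\alpha)\big(h(\bc_{i-1})-h^*\big)+5J\theta+\Big(14\alpha\sqrt J-\frac{1-\alpha}8\Big)\theta\,\E[Z\mid\bc_{i-1}]\\
&\le(1-\alpha)\big(h(\bc_{i-1})-h^*\big)+5J\theta~,
\end{align*}
because $14\alpha\sqrt J=1/16$. It follows that
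\[
\E[h(\bc_K)-h^*]\le2LR\,e^{-\alpha K}+\frac{5J\theta}\alpha\le\frac\epsilon{10}~.
\]
By Markov's inequality, $f_\rho(\bc_K)-h^*\le\epsilon/2$ with probability at least $4/5$.

Finally, apply Lemma~\ref{lem:sim} with $\gamma=1/10$ to the entire run. The quantum algorithm succeeds with probability at least $7/10$. By \eqref{eq:weight}, its number of queries is
\[
O\Big(1+\frac{KJ\sqrt d\,DL}\theta\Big)=O\big(\sqrt d\,\kappa J^3\log\kappa\big)=O\big(\sqrt d\,\kappa\log^4\kappa\big)~.
\]
This proves the theorem.

\section{Proof of Theorem~\ref{thm:nonconvex}}

Let $\rho=\delta\epsilon/2L\le\delta/2$ and $h=f_\rho$. Then $h(\bc_0)-\inf h\le\Delta+2\rho L\le2\Delta$. By Lemma~\ref{lem:KS}, it suffices to find a $(\delta/2,\epsilon)$-stationary point of $h$. For the dimension-free bound we argue as in \citet{KS}, using the following result.

\begin{theorem}[\citealp{CMO}]\label{thm:CMO}
Let $h$ be Lipschitz and continuously differentiable, with $h(\bc_0)-\inf h\le\Delta_h$. Suppose that unbiased estimates of $\nabla h$ with second moment at most $\sigma^2$ are available. For $\nu>0$ and $0<\epsilon\le\sigma$, a classical algorithm using $O\big((1+\frac{\Delta_h}{\nu\epsilon})\frac{\sigma^2}{\epsilon^2}\big)$ estimates outputs $\bx$ with $\E[\dist(\zero,\partial_\nu h(\bx))]\le\epsilon$.
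\end{theorem}

Apply this theorem with $\nu=\delta/2$, accuracy $\epsilon/3$, and the estimator of Lemma~\ref{lem:est}. By Markov's inequality it succeeds with probability at least $2/3$, and it uses $O(L^2\Delta/\delta\epsilon^3)$ queries.

For the other bound we may assume that $d\le L^2/\epsilon^2$, since otherwise the bound just proved is at least as good. Proposition~\ref{prop:epoch} applies to $h$ with $G=\nabla h$, $\ell=L$ and $\beta=4dL/\rho=8dL^2/\delta\epsilon$. Set
\[
D=\frac\delta{64\sqrt J},\qquad\theta=\frac{\epsilon D}{64J},\qquad K=\Big\lceil\frac{2\Delta}{J\theta}\Big\rceil=O\Big(\frac{\sqrt J\,\Delta}{\delta\epsilon}\Big)~.
\]
The condition on $N$ becomes
\[
2^{J-1}\ge\max\big\{(64J)^2,~64d\sqrt J\big\}\cdot\frac{L^2}{\epsilon^2}~,
\]
which holds for some $J=O(\log(L/\epsilon))$. This is the only place where the smoothness constant of $f_\rho$ affects the query count.

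Run $K$ epochs. Epoch $i$ has center $\bc_{i-1}$, and $\bc_i$ is a uniformly random point among its $N$ outputs. At the end, return the center of a uniformly random epoch. Let $Z_i$ be the variable that Proposition~\ref{prop:epoch} associates with epoch $i$. Summing \eqref{eq:descent} over the epochs gives
\[
\frac1K\sum_{i=1}^K\E[Z_i]\le8\Big(5J+\frac{2\Delta}{K\theta}\Big)\le48J~.
\]
So with probability at least $4/5$, the selected epoch has $Z_i\le256J$. In that case, \eqref{eq:cert} shows that its points satisfy
\[
\norm{\bx_t-\bc_{i-1}}\le32D\sqrt J=\frac\delta2,\qquad\Big\|\sum_t\lambda_t\nabla h(\bx_t)\Big\|\le\frac{64J\theta}D=\epsilon~.
\]
Hence $\bc_{i-1}$ is $(\delta/2,\epsilon)$-stationary for $h$. Lemma~\ref{lem:sim} with $\gamma=1/10$ gives a quantum algorithm that succeeds with probability at least $7/10$. By \eqref{eq:weight}, its number of queries is
\[
O\Big(1+\frac{KJ\sqrt d\,DL}\theta\Big)=O\Big(\frac{\sqrt d\,L\Delta}{\delta\epsilon^2}J^{5/2}\Big)~,
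\]
as claimed.

\section{Proof of Theorem~\ref{thm:lower}}

In part 2, set $\kappa=L/\epsilon$, $R=20\delta$ and $\bc_0=\zero$. In both parts, let $r=\min\{d,\lfloor(\kappa/40)^2\rfloor\}$, and let $n$ be the largest odd integer not exceeding $\kappa/(40\sqrt r)$. Then $n\ge\kappa/(120\sqrt r)$, so it suffices to prove a lower bound of $\Omega(rn)$.

Let $B\in\{\pm1\}^{r\times n}$ be a table whose row sums $\sigma_1,\dots,\sigma_r$ all lie in $\{\pm1\}$. Let $\xi=(j,i)$ be uniform in $[r]\times[n]$, and define the convex, $L$-Lipschitz components
\[
F(\bx;(j,i))=\frac L2\Big(B_{ji}\,x_j+(\norm{\bx}-R)_+\Big)~.
\]
The gradient oracle prepares the uniform superposition over $\xi$ and then, controlled on $\xi$, writes a subgradient of $F(\,\cdot\,;\xi)$. We have
\[
f(\bx)=\inner{\bmu,\bx}+\frac L2(\norm{\bx}-R)_+,\qquad\bmu=\frac L{2rn}(\sigma_1,\dots,\sigma_r,0,\dots,0),\qquad\frac{20L}\kappa\le\norm{\bmu}\le\frac{60L}\kappa~.
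\]
Since also $\norm{\bmu}\le L/2$, the minimum of $f$ is $-R\norm{\bmu}$, and it is attained in $\B(\zero,R)$. In part 2 the initial gap is thus at most $1200\,\delta\epsilon$.

We first show that every valid output $\bx$ is nonzero and satisfies
\begin{equation}\label{eq:angle}
\inner{-\bmu,\bx}\ge0.95\norm{\bmu}\norm{\bx}~.
\end{equation}
In part 1 this follows from $\epsilon\le R\norm{\bmu}/20$ and $\norm{\bx}\le R$. In part 2, stationarity gives $\norm{\bmu+\bw}\le\epsilon\le\norm{\bmu}/20$, where $\bw\ne\zero$ is a nonnegative combination of points $\by$ with $\norm{\by}\ge20\delta$ and $\norm{\by-\bx}\le\delta$. Each such $\by$ makes an angle of at most $\arcsin(1/20)$ with $\bx$, and hence so does $\bw$. The angle between $\bw$ and $-\bmu$ is also at most $\arcsin(1/20)$, and \eqref{eq:angle} follows. By Cauchy--Schwarz, \eqref{eq:angle} implies that $\sigma_jx_j<0$ for at least $0.9r$ indices $j\in[r]$.

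We conclude with the adversary argument of \citet{Ambainis}. Draw an admissible table $B$ uniformly. Draw $(j,i)$ uniformly among the $r(n+1)/2$ positions with $B_{ji}=\sigma_j$, and let $B'$ be $B$ with that entry flipped. The flip negates $\sigma_j$. The triples $(B,j,i)$ and $(B',j,i)$ have the same law, and $j$ is uniform and independent of $B$. The event $\sigma_jx_j<0$ therefore has probability at least $\frac23\cdot0.9=0.6$ when the algorithm runs on $B$, and at most $0.4$ when it runs on $B'$. With measurements deferred, the two final states must satisfy $\E\norm{\psi_B-\psi_{B'}}^2\ge0.04$.

The only operations that depend on the table are controlled by $\xi$, and they agree for $B$ and $B'$ unless $\xi=(j,i)$. Let $\Pi$ be the projection onto this value of $\xi$. If the states entering such an operation are $\psi$ and $\psi'$, their inner product changes by at most
\[
2\norm{\Pi\psi}\norm{\Pi\psi'}\le\norm{\Pi\psi}^2+\norm{\Pi\psi'}^2~.
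\]
Given either table, $(j,i)$ is uniform over at least $rn/2$ positions, so the right-hand side has expectation at most $4/rn$. After $T$ queries we thus have $\E\norm{\psi_B-\psi_{B'}}^2\le8T/rn$. Hence $T\ge rn/200$, which proves the theorem.

\appendix

\section{Compression Lemma}

The construction below is the Cayley transducer of \citet{CGWZ}, run by the catalyst reuse argument of \citet{BJY}. We include a proof because our operators are unbounded, and we control them only on the states that actually occur. Recall that $C_\omega(\sY)=(1+i\omega\sY)(1-i\omega\sY)^{-1}$.

\begin{lemma}\label{lem:compress}
Let $\psi_0$ be a known unit vector in a Hilbert space $\mathcal H$, let $U_1,\dots,U_M$ be known unitaries, and let $\sY_1,\dots,\sY_M$ be self-adjoint. For $\omega>0$, define $\psi_t=U_tC_\omega(\sY_t)\psi_{t-1}$. Suppose that each $\psi_{t-1}$ lies in the domain of $\sY_t$, with $\norm{\sY_t\psi_{t-1}}\le1$. Then for every integer $q\ge1$, a circuit with $q$ controlled calls to $\bigoplus_{t=1}^MC_1(\sY_t)$ prepares $\psi_M$, tensored with a fixed state, up to error $2\sqrt{2M\omega/q}$.
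\end{lemma}

\begin{proof}
Let $\chi_t=(1-i\omega\sY_t)^{-1}\psi_{t-1}$ and $v_t=\sqrt\omega\,(1+i\sY_t)\chi_t$. The operator $(1-i\omega\sY_t)^{-1}$ is a contraction that commutes with $\sY_t$, so
\[
\norm{v_t}^2=\omega\big(\norm{\chi_t}^2+\norm{\sY_t\chi_t}^2\big)\le2\omega~.
\]
Let $V$ be the reflection of $\reals^2$ that fixes $(1,\sqrt\omega)$ and negates the orthogonal vector $(-\omega,\sqrt\omega)$. We let it act on $\mathcal H\oplus\mathcal H$. Since $(\psi_{t-1},v_t)=(1,\sqrt\omega)\otimes\chi_t+(-\omega,\sqrt\omega)\otimes i\sY_t\chi_t$, we have
\[
V(\psi_{t-1},v_t)=\big((1+i\omega\sY_t)\chi_t,~\sqrt\omega\,(1-i\sY_t)\chi_t\big)=\big(C_\omega(\sY_t)\psi_{t-1},~C_1(\sY_t)^{-1}v_t\big)~.
\]
Define a unitary $S$ on $\mathcal H\oplus\mathcal H^M$, with summands numbered $0,\dots,M$, as follows. For $t=1,\dots,M$, apply $V$ to summands $0$ and $t$, and then apply $U_t$ to summand $0$. At the end, apply $\bigoplus_tC_1(\sY_t)$ once to summands $1,\dots,M$. Writing $v=(v_1,\dots,v_M)$, the identity above gives $S(\psi_0,v)=(\psi_M,v)$.

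Now work in $\mathcal H^q\oplus\mathcal H^M$. For $l=1,\dots,q$, apply $S$ to the $l$-th copy of $\mathcal H$ together with $\mathcal H^M$. This circuit makes $q$ calls, and it maps
\[
q^{-1/2}(\psi_0,\dots,\psi_0,v)\quad\text{to}\quad q^{-1/2}(\psi_M,\dots,\psi_M,v)~.
\]
We run it on the known unit vector $q^{-1/2}(\psi_0,\dots,\psi_0,0)$. By unitarity, the result is within $2\norm{v}/\sqrt q\le2\sqrt{2M\omega/q}$ of $q^{-1/2}(\psi_M,\dots,\psi_M,0)$. This last vector is $\psi_M$ tensored with the uniform superposition over $l\in[q]$.
\end{proof}

\end{document}
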